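\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator{\Red}{Red}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\fA}{\mathfrak A}
\newcommand{\fO}{\mathfrak O}
\newcommand{\fL}{\mathfrak L}
\newcommand{\fJ}{\mathfrak J}
\newcommand{\fN}{\mathfrak N}
\newcommand{\sC}{\mathscr C}
\newcommand{\cI}{\mathcal I}
\newcommand{\cE}{\mathcal E}
\newcommand{\E}{\mathsf E}
\newcommand{\eps}{\varepsilon}
\newcommand{\Vb}{\overline V_{k,a}}

\title[Lattices in crystalline representations]{Stable lattices in two-dimensional crystalline representations of arbitrary weight and slope}
\author{Claude}
\date{Autonomous unpublished manuscript}

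\begin{document}

\begin{abstract}
Arsovski computed the semisimplified reductions of the crystalline representations $V_{k,a}$ over the ``non-subtle'' components of weight space. For $p\ge 11$, and for every weight and slope, we determine all stable lattices in $V_{k,a}$ and their reductions whenever the semisimplified reduction is a sum of two characters whose ratio is ramified and is not $\omega^{\pm1}$. The relevant parameters lie on explicit affinoids indexed by integers $d$. On the $d$-th affinoid, $V_{k,a}$ is reducible modulo $p\,d\,(k-1-d)$ and modulo no smaller ideal.
\end{abstract}

\maketitle

\section{Introduction and results}

\subsection{Background}
Fix a prime $p$, an integer $k\ge2$, and $a\in\overline\Z_p$ with $v_p(a)>0$. Let $V_{k,a}$ be the irreducible crystalline representation of $G_{\Q_p}$ with Hodge--Tate weights $(0,k-1)$ for which Frobenius on $D_{\rm cris}(V_{k,a}^*)$ has characteristic polynomial $T^2-aT+p^{k-1}$. Let $\Vb$ be its semisimplified reduction. We write $\chi$ for the cyclotomic character, $\omega$ for its reduction, and $\mu_\lambda$ for the unramified character taking geometric Frobenius to $\lambda$.

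The main theorems of \cite{Ars} compute $\Vb$ when $k\not\equiv3,\dots,2\lfloor v_p(a)\rfloor+3 \bmod p-1$, a condition which forces $v_p(a)<\frac{p-1}2$. Other results cover small slopes \cite{BG,BGR,GM}, very large slopes \cite{BLZ,BL}, the exceptional weights of the zig-zag conjecture \cite{Gha}, and most fractional slopes below $p-1$ in large weight \cite{BGV}. For $p\ge11$, the ghost theorem of Liu, Truong, Xiao, and Zhao \cite{LTXZ} determines the slopes at which a very generic reducible representation can occur as $\Vb$; see also \cite{BP}.

Our subject is what semisimplification forgets. If $\Vb$ is irreducible, there is only one stable lattice up to homothety. If $\Vb$ is a sum of two distinct characters, the stable lattices form a segment in the tree of $\mathrm{PGL}_2$, whose length measures the congruence between $V_{k,a}$ and a reducible representation \cite{BC}. The closest work on integral structures that we know of is the study of peu and tr\`es ramifi\'ee reductions in slope one in \cite{BGR}, and the local constancy modulo $p^n$ proved in \cite{Tor}. We compute the segment, with no condition on the weight or the slope.

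\subsection{Results}
From now on $p\ge11$. Put $q=p-1$, $h=k-1$, and $D=\lfloor h/(p+1)\rfloor$. Call $\chi_1\oplus\chi_2$ \emph{generic} if $\chi_1/\chi_2$ is ramified and different from $\omega^{\pm1}$. For $0\le d\le D$ define
\[
\Red(d,\lambda)=\mu_\lambda\omega^{h-d}\oplus\mu_{\lambda^{-1}}\omega^d,\qquad
\rho_d=p^d\binom zd\Big/\binom{Z+d}d,
\]
where $z=\lfloor (h-2d)/q\rfloor$ and $Z=z+h-2d$. Note that $z\ge d$.

An \emph{index} is an integer $d\in[1,D]$ with $2d\not\equiv h\bmod q$. A \emph{centre} is an element $c\in\frac12\Z\cap(0,D)$ with $2c\equiv h\bmod q$. Its \emph{depth} is $v_p(h-2c)$. We put $\gamma_c=\rho_{c^-}\rho_{c^+}$, where $c^-<c<c^+$ are the nearest integers on either side of $c$.

Order the centres once and for all by decreasing depth, breaking ties arbitrarily. Given an index $d$, cut $[0,D]$ at the first centre and keep the piece containing $d$. Cut that piece at the first centre in its interior, and continue as long as possible. The centres $c_1,\dots,c_l$ that are used form the \emph{path} of $d$. Starting from $\beta_0=\alpha\in\overline\Q_p^\times$, and writing $\gamma=\gamma_{c_i}$, do the following for $i=1,\dots,l$:
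\begin{equation}\label{rec}
\begin{aligned}
&\text{if $d<c_i$, require $v_p(\beta_{i-1}^2)\le v_p(\gamma)$ and put }\beta_i=\beta_{i-1}+\gamma/\beta_{i-1};\\
&\text{if $d>c_i$, require $v_p(\beta_{i-1}^2)\ge v_p(\gamma)$ and put }\beta_i^{-1}=\beta_{i-1}^{-1}+\beta_{i-1}/\gamma.
\end{aligned}
\end{equation}
Let $\sC_d$ be the set of $\alpha$ which meet these requirements and for which $\ell_d(\alpha)=\beta_l/\rho_d$ is a unit. Let $\lambda_d(\alpha)$ be the reduction of this unit.

The valuation of $\beta_{i-1}$ is the minimum (if $d<c_i$) or maximum (if $d>c_i$) of $v_p(\beta_i)$ and $\frac12v_p(\gamma)$. Hence $\sC_d$ is an affinoid contained in a circle, and $\ell_d$ is a finite map from it onto the unit circle. If all inequalities in \eqref{rec} are strict, then $\sC_d$ is the whole circle $v_p(\alpha)=v_p(\rho_d)$ and $\lambda_d(\alpha)\equiv\alpha/\rho_d$.

Our main result describes the lattices.

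\begin{theorem}\label{main1}
Let $d$ be an index, $\alpha\in\sC_d$, $a=\alpha+p^{k-1}/\alpha$, and $\lambda=\lambda_d(\alpha)$. Suppose that $\Red(d,\lambda)$ is generic. Then $v_p(a)>0$ and $\Vb\cong\Red(d,\lambda)$. Moreover, put
\[
\nu=1+v_p\big(d\,(k-1-d)\big),
\]
and take coefficients in a finite extension of $\Q_p(a)$ with uniformizer $\varpi$.
\begin{enumerate}
\item Up to homothety, the stable lattices in $V_{k,a}$ form a segment with $\nu/v_p(\varpi)$ edges. The two ends reduce to the two non-split extensions with semisimplification $\Red(d,\lambda)$. All other lattices have split reduction.
\item For one of the ends $T$, and a lift $\tilde\lambda$ of $\lambda$, the module $T/p^\nu T$ is an extension of $\mu_{\tilde\lambda}\chi^{k-1-d}$ by $\mu_{\tilde\lambda^{-1}}\chi^d$. The trace of $V_{k,a}$ is not a sum of two characters modulo $p^\nu\varpi$.
\end{enumerate}
\end{theorem}

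The second result says that nothing has been missed.

\begin{theorem}\label{main2}
Let $k\ge2$ and $v_p(a)>0$ be arbitrary. If $\Vb$ is reducible and generic, then there are an index $d$ and a root $\alpha\in\sC_d$ of $T^2-aT+p^{k-1}$ such that $\Vb\cong\Red(d,\lambda_d(\alpha))$.
\end{theorem}

In particular, the exponent of the congruence is always an integer between $1$ and $1+2\log_pk$, however ramified $a$ is. The next statement specializes theorem~\ref{main1} to the reducible cases of \cite[Theorem~2]{Ars}. It recovers the value of $\lambda$ found there, and shows that the lattices are governed by a new family of concentric disks in weight space, centred at $k=d+1$.

\begin{corollary}\label{cor}
Write $k-2=s+qz$ with $1\le s\le q$. Suppose that $1\le d\le z$ and $v_p(a)=d+v_p\binom zd\le\frac{s-2}2$. Let $\lambda$ be the reduction of $\binom{s+1-d}d\,a\big/\big(p^d\binom zd\big)$. Unless $(s,d,\lambda)=(q,1,\pm1)$, the conclusions of theorem~\ref{main1} hold with $\nu=1+v_p(k-1-d)$.
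\end{corollary}

Here are three instances of theorem~\ref{main1}. The reduction in the first row also appears in the table of \cite{Ars}; the other two weights are ``subtle''.
\[
\begin{array}{ccc|c|l|c}
p&k&a&d&\Vb&\nu\\\hline
11&38&121&2&\mu_7\omega^5\oplus\mu_8\omega^2&1\\
11&47&121&2&\omega^4\oplus\omega^2&2\\
11&365&11&1&\omega^3\oplus\omega&3
\end{array}
\]

We do not treat $p\le7$ or the non-generic reducible reductions, and we do not identify $\Vb$ when it is irreducible. The bound on $p$ enters through our estimates. The classical congruences $\tau(n)\equiv n^2\sigma_7(n)\bmod27$ and $\tau(n)\equiv n\sigma_9(n)\bmod 25$ have exactly the shape of theorem~\ref{main1}(2), with $k=12$ and $d=2,1$. The second one, where the ratio of the characters is $\omega$, is known to refine to a congruence modulo $125$. So the formula for $\nu$ should not be expected to hold without a genericity hypothesis.

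We write down Pad\'e approximants that form a basis of Kisin's $\varphi$-module on an annulus, and correct them until Frobenius is integral. Integral descent from Kisin's module was used for large slopes by Bergdall and Levin \cite{BL}, and hypergeometric polynomials occur in unpublished work of Yamashita and Yasuda cited in \cite{BGR}. A single step of \eqref{rec} appears in slope one in \cite{BGR}, and the nesting of the steps parallels the near-Steinberg ranges of \cite{LTXZ}. Bounding the locus of a given reduction by Breuil--M\'ezard multiplicities, as we do for theorem~\ref{main2}, is an idea of Rozensztajn \cite{Roz}.

\section{Computing the lattices by computing a Frobenius matrix}\label{sec2}

Put $\pi=-p$, and let $G_\infty\subset G_{\Q_p}$ fix a compatible system of $p$-power roots of $\pi$. We enlarge the coefficient field freely. We use the variables
\[
u=U^q,\qquad U=\pi^{1/q}X,\qquad x=X^q=u/\pi,
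\]
with $\varphi(U)=U^p$, so that $\varphi(X)=\pi X^p$.

Let $v_p(\alpha)<h/2$. Consider the filtered $\varphi$-module with eigenvalues $\alpha,p^h/\alpha$ and jumps $0,h$ whose filtration is not $\varphi$-stable. Kisin \cite[\S1.2]{Kis06} attaches to it a vector bundle on the open $u$-disk, with a Frobenius which is an isomorphism away from $x=1$. Let $\mathcal M$ be the dual bundle, pulled back to the $U$-disk. By construction, on $v_p(u)>1/p$ we have
\begin{equation}\label{M}
\mathcal M=\Big\{\binom f{f'}:\ (1-x)^h\mid f+f'\Big\},\qquad
\varphi\binom f{f'}=\binom{\alpha^{-1}\varphi(f)}{p^{-h}\alpha\,\varphi(f')}.
\end{equation}
The filtered module is admissible if and only if the bundle is \'etale over the Robba ring. The \'etale model is then unique, and gives the covariant \'etale $\varphi$-module of $V_{k,a}|_{G_\infty}$; see \cite[1.3.8, 2.1.5]{Kis06} and \cite[6.3.3]{Ked}. In rank one, the same construction attaches to $\mu_\lambda\chi^i$ a basis vector $\mathbf w$ such that $U^{-i}\mathbf w$ descends to the $u$-annulus and $\varphi(\mathbf w)=\lambda(1-x^{-1})^{-i}\mathbf w$.

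Fix an index $d$ and put
\[
d^*=h-d,\qquad b=dd^*,\qquad e=d^*-d=m+qz\quad(0<m<q),
\]
so that $Z=pz+m$. Let $\mathscr A$ be the closed annulus bounded by the \emph{inner circle} $v_p(X)=\frac13$ and the \emph{outer circle} $v_p(X)=-\frac2{3p}$. On each circle $v_p$ denotes the Gauss valuation. The map $\varphi$ carries functions on the inner circle isometrically to functions on the outer one.

A \emph{frame} is a basis $\mathbf w=(\mathbf w_1,\mathbf w_2)$ of $\mathcal M$ on $\mathscr A$ such that $X^{-d}\mathbf w_1$ and $X^{-d^*}\mathbf w_2$ depend only on $x$. Its \emph{matrix} $P$ is defined on the outer circle by $\varphi(\mathbf w)=\mathbf wP$. A change of frame replaces $P$ by $G^{-1}P\varphi(G)$. In all such matrices the exponents of $X$ are congruent to $\left(\begin{smallmatrix}0&m\\-m&0\end{smallmatrix}\right)$ modulo $q$, and we tacitly consider only matrices of this kind.

Let $\tau=\frac13,\frac16,-\frac16,-\frac13$ for $m=1,2,q-2,q-1$, and $\tau=0$ otherwise. On either circle, write $p^s\mathcal O$ for the functions of valuation at least $s$, and put
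\begin{gather*}
\fA=\begin{pmatrix}\mathcal O&p^\tau\mathcal O\\p^{-\tau}\mathcal O&\mathcal O\end{pmatrix},\qquad
\fO=\begin{pmatrix}\mathcal O&p^\tau\mathcal O\\bp^{-\tau}\mathcal O&\mathcal O\end{pmatrix},\\
\fL=\begin{pmatrix}\mathcal O&p^\tau\mathcal O\\bp^{-\tau}\mathcal O&b\mathcal O\end{pmatrix},\qquad
\fJ=\begin{pmatrix}b\mathcal O&p^\tau\mathcal O\\bp^{-\tau}\mathcal O&b\mathcal O\end{pmatrix}.
\end{gather*}
Then $\fA$ and $\fO$ are rings, $\fJ$ is an ideal of $\fO$, and $\fO\fL\fA\subset\fL$.

Let $\fN$ consist of the matrices $(f_{ij})$ on the outer circle with
\[
v_p(f_{11}),\,v_p(f_{22})\ge v_p(bX^{-q}),\quad v_p(f_{12})>v_p(X^{m-q}),\quad v_p(f_{21})>v_p(bX^{-m}).
\]
With $\theta_0=v_p(X^{-q})=\frac{2q}{3p}\in(\frac12,\frac23)$ we have $p^{\theta_0}\fJ\subset\fN$. Write $\E_{ij}$ for the matrix units. The set $\fN$ is stable under multiplication by itself, by integral diagonal matrices, and by $X^{m-q}\E_{12}$ and $bX^{-m}\E_{21}$. It also contains both products of the last two matrices.

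Put $\Lambda(\ell)=\diag(\ell^{-1},\ell)$ and $J(x)=\diag((1-x)^d,(1-x)^{d^*})$, and let $J_0=J(x)$, $J_\infty=J(x^{-1})$. Call $P$ \emph{normal with parameter $\ell$} if
\[
P\in\Lambda(\ell)J_\infty^{-1}\varphi(J_0)+b_1X^{m-q}\E_{12}+b_2\,bX^{-m}\E_{21}+\fN
\]
for constant units $\ell,b_1,b_2$.

\begin{proposition}\label{normal}
Suppose that some frame has a normal matrix, whose parameter $\ell$ reduces to $\lambda$, and that $\Red(d,\lambda)$ is generic. Then the conclusions of theorem~\ref{main1} hold, with $\tilde\lambda\equiv\ell\bmod p^{1/2}$.
\end{proposition}

\begin{proof}
Changing the frame by $\prod_{i\ge1}\varphi^i(J_0)$ removes the factor $\varphi(J_0)$. The part $P_+$ of $P$ of positive degree in $X$ then lies in $\fN$. Change the frame by $1+P_+\Lambda(\ell)^{-1}$, which is invertible on the whole disk bounded by the outer circle. This does not alter $P$ modulo $\fN$. The entries of $P-\Lambda(\ell)$ have valuation at least $\frac2{3p}$, and $\varphi$ raises the valuation of $P_+$ by at least $\frac13$. So the valuation of the positive part increases by at least $\frac2{3p}$. Iterating and passing to the limit, we may assume that $P_+=0$.

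Now $P$ is holomorphic and invertible on $v_p(X)\le-\frac2{3p}$. The rule $\mathbf w=\varphi(\mathbf w)P^{-1}$ therefore extends the frame, one annulus at a time, to a basis over the Robba ring. Substitute $X^{-1}=\pi^{1/q}U^{-1}$, note that $\frac1q>\frac2{3p}$, and rescale $\mathbf w_2$ by a constant. For any $\sigma\ne0$ we get a basis with matrix
\[
\begin{pmatrix}\lambda_1(1-x^{-1})^{-d}+O(pb)&\sigma\,(b_1U^{m-q}+o(1))\\
\sigma^{-1}\pi b\,(b_2U^{-m}+o(1))&\lambda_2(1-x^{-1})^{-d^*}+O(pb)\end{pmatrix}.
\]
Here sizes are measured at $|U|=1$, and $\lambda_1^{-1}\equiv\lambda_2\equiv\ell\bmod p^{1/2}$.

For $0\le v_p(\sigma)\le v_p(pb)=\nu$ this matrix is integral and invertible. So the filtered module is admissible, and we obtain $G_\infty$-stable lattices $T_\sigma$ with semisimplified reduction $\Red(d,\lambda)$. The reductions of $T_1$ and $T_{pb}$ are not split. Indeed, a splitting would give a solution of $\lambda'\varphi(f)-f=\lambda''U^{-i}$ in $\overline{\mathbb F}_p((U))$ with $\lambda'\lambda''\ne0$ and $0<i<p$, whereas a pole of the left side has order divisible by $p$.

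When the two residual characters are distinct, the stable lattices form a path whose ends are the lattices with non-split reduction, and its length is the valuation of the ideal of reducibility of the trace \cite{BC}. Thus the path for $G_\infty$ is the segment from $T_1$ to $T_{pb}$. It is finite, so the representation is irreducible and $v_p(a)>0$.

The path for $G_{\Q_p}$ is a subsegment with two distinct ends. For a character $\psi\ne\omega$ modulo $p$, restriction $H^1(G_{\Q_p},\psi)\to H^1(G_\infty,\psi)$ is injective \cite[Lemma~5.4.2]{GLS}. So these ends are also ends for $G_\infty$, and the segments coincide. Ends likewise remain ends under extension of the coefficient field, which gives (1) over every field. Finally, the matrix of $T_1$ is triangular modulo $pb$, and $G_\infty$ surjects onto $G_{\Q_p}^{\rm ab}$. Together with $\det V_{k,a}=\chi^h$ this gives (2).
\end{proof}

Theorem~\ref{main1} is thereby reduced to the construction of a frame with a normal matrix.

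\section{Combinatorics}

Write $(y)_l$ for the rising factorial and $F[y_1,y_2;y_3]={}_2F_1(y_1,y_2;y_3;\frac x{x-1})$. Define
\[
\mathcal Y(\zeta,x,\xi)=J(x)\begin{pmatrix}
F[-d,d^*;-\zeta]&\dfrac{\xi\,F[1-d,1+d^*;1-\zeta]}{\zeta(1-x)}\\[8pt]
-\dfrac{bx\,F[1+d,1-d^*;2+\zeta]}{(1+\zeta)\,\xi\,(1-x)}&F[d,-d^*;1+\zeta]\end{pmatrix},
\]
and put
\[
Y_0=\mathcal Y(z,x,X^m),\qquad Y_\infty=\mathcal Y(-Z-1,x^{-1},X^{m-q}).
\]
For an index $d$, all these series terminate before a denominator vanishes. Objects with subscript $0$ are measured on the inner circle and those with subscript $\infty$ on the outer one. A statement without subscripts refers to both.

The \emph{symmetry} $(d,d^*,m)\mapsto(d^*,d,q-m)$ replaces $(z,Z)$ by $(-1-z,-1-Z)$. It conjugates $Y$ by $\left(\begin{smallmatrix}0&1\\b&0\end{smallmatrix}\right)$. This conjugation inverts $\Lambda(\ell)$ and respects $\fO$, $\fJ$, $\fN$, and normality.

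\begin{lemma}\label{frame}
We have $\det Y=\det J$, and there is a frame with matrix
\[
P=Y_\infty^{-1}\,\Lambda(\alpha/\rho_d)\,\varphi(Y_0).
\]
\end{lemma}

\begin{proof}
If $S\subset\Z$ has $h+1$ elements, then $\sum_{i\in S}x^i/\prod_{l\in S\setminus\{i\}}(l-i)$ is divisible by $(1-x)^h$, because an $h$-th divided difference kills polynomials of degree less than $h$. Apply this to $[0,d]\cup[z+1,z+d^*]$ and to $[0,d-1]\cup[z,z+d^*]$, and split each sum according to the two intervals. By \eqref{M}, the columns of
\[
W_d=\sum_{i\ge0}\frac{(-x)^i}{i!}\begin{pmatrix}
\dfrac{(z-i)!\,X^d}{(d-i)!\,(z+d^*-i)!}&\dfrac{(z-1-i)!\,X^{d+m}}{d\,(d-1-i)!\,(z+d^*-i)!}\\[10pt]
\dfrac{(-1)^{d+1}(z-d+i)!\,X^{d^*+q-m}}{(d^*-1-i)!\,(z+1+i)!}&\dfrac{(-1)^d(z-d+i)!\,X^{d^*}}{d\,(d^*-i)!\,(z+i)!}
\end{pmatrix}
\]
lie in $\mathcal M$. Here each sum stops before a factorial in its denominator acquires a negative argument. Read each entry as a hypergeometric series from its lowest term and from its highest term, and use Pfaff's identity ${}_2F_1(y_1,y_2;y_3;x)=(1-x)^{-y_1}F[y_1,y_3-y_2;y_3]$. The result is
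\begin{equation}\label{W}
\begin{aligned}
W_d&=\diag\Big(\frac{z!\,X^d}{d!\,(Z+d)!},\ \frac{(-1)^d(z-d)!\,X^{d^*}}{d\;d^*!\;z!}\Big)Y_0\\
&=\diag\Big(\frac{(-1)^d(z-d)!\,X^{pd}}{d!\;Z!},\ \frac{(-1)^hZ!\,X^{pd^*}}{d\;d^*!\,(Z+d)!}\Big)Y_\infty.
\end{aligned}
\end{equation}
The determinant of $W_d$ has degrees from $h$ to $ph$ and is divisible by $(1-x)^h$. So it is a non-zero multiple of $X^h(1-x)^h$. Hence $\det Y=\det J$ and $W_d$ is a frame. The formula for $P$ follows from \eqref{M} and \eqref{W}.
\end{proof}

The coefficient of order $l$ in $\zeta^{-1}F[1-d,1+d^*;1-\zeta]$ is
\[
\binom{l-d}l\binom{l+d^*}l\sum_{i=0}^l\binom li\frac{(-1)^i}{\zeta-i},
\]
and the coefficient of order $l+1$ in $F[-d,d^*;-\zeta]$ is $b/(l+1)$ times this. The second row of $\mathcal Y$ is obtained by symmetry, and has its poles at $\zeta<0$. Euler's transformation of ${}_2F_1$ gives, for $n\ge0$,
\begin{equation}\label{res}
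\operatorname{Res}_{\zeta=n}\mathcal Y=\binom{n-d}n\binom{n+d^*}n\,\xi x^n\,(\E_{12}\mathcal Y)|_{\zeta=n}.
\end{equation}

After expanding the powers of $1-x$, we have written $Y-J$ as a sum of \emph{terms}. A term is a power of $X$, times one of $b\E_{11},\E_{12},b\E_{21},b\E_{22}$, times a polynomial in $d$ and $d^*$, divided by some $\zeta-i$. The \emph{height} of $X^t$ on the inner circle, and of $X^{-pt}$ on the outer circle, is $t$.

In $Y_0$ the denominator of a term of height $t$ is $(e-j)/q$ for some $j\equiv e\bmod q$ with $|j|\le t$. In $Y_\infty$ it is either a unit or $-p(e-j)/q$ for such a $j$. We say that the term \emph{belongs to} $j$, and that both have \emph{depth} $v_p(e-j)$. The remaining terms of $Y_\infty$ have depth $0$. Among them are the two \emph{leading terms} $-X^{m-q}\E_{12}/(Z+1)$ and $bX^{-m}\E_{21}/Z$.

An integer $j\equiv e\bmod q$ with $j\ne e$ is a \emph{resonance} if $|j|\le10v+1$, where $v$ is its depth. In that case every other $j'\equiv e\bmod q$ with $v_p(e-j')\ge v$, including $j'=e$, satisfies
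\begin{equation}\label{sep}
|j'|\ge qp^v-10v-1\ge R_v:=90v+9.
\end{equation}
So resonances have distinct depths and satisfy $|j|<e$. A term is \emph{resonant} if it belongs to a resonance. We write $\lg y=\max\{0,\lfloor\log_py\rfloor\}$.

\begin{lemma}\label{terms}
Consider a term of height $t$ and depth $v'$.
\begin{enumerate}
\item It lies in $p^{\max\{0,(t-1)/6\}-v'}\fJ$. If it is not resonant, $-v'$ may be omitted.
\item If it is not resonant and $t\ge3$, it lies in $p^{2/3+2v'}\fJ$.
\item If it is neither resonant nor leading, it lies in $\fN$ (after applying $\varphi$, in the case of $Y_0$).
\end{enumerate}
Parts (1) and (2) hold with $\fA$ in place of $\fJ$ if the numerator $f(d,d^*)$ is replaced by $(f(d+N,d^*-N)-f(d,d^*))/N$ for an integer $N\ne0$.
\end{lemma}

\begin{proof}
In $Y_0$ the polynomial is an integer times a product of binomial coefficients of order at most $t/q$, divided at worst by a positive integer at most $t/q$. That division costs at most $\lg(t/q)$ in valuation, and so does a difference quotient. The power of $X$ has valuation $t/3$. In $Y_\infty$ the costs are $\lg(pt/q)$, the power of $X$ has valuation $2t/3$, and the denominator has valuation at most $1+v'$. Since $|\tau|\le\frac13$ and $q\ge10$, for $t\ge3$ both kinds of terms lie in $p^{\vartheta(t)-v'}\fJ$, where
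\begin{equation}\label{vth}
\vartheta(t)=\tfrac{t-1}3-2\lg(t/q)\ \ge\ \tfrac{t+1}6.
\end{equation}
Here $2\lg(t/q)$ vanishes for $t<110$ and is at most $t/55$. A non-resonant term has $v'=0$ if $t<12$, and $v'\le(t-2)/10$ otherwise. This gives $\vartheta(t)-v'\ge\frac{t+1}6$ and $\vartheta(t)-3v'\ge\frac23$, which settles the case $t\ge3$.

For $t<3$ there are no logarithmic costs. A term belonging to no $j$ has an integral coefficient. It lies in $p^{2t/3}\fJ$ if $pt<q-2$, and in $p^{2t/3-|\tau|}\fJ$ in any case. Unless it is leading it has $pt\ge q$. Parts (1) and (3) follow for these terms.

Otherwise, by symmetry, the term belongs to $j=m\in\{1,2\}$. It is then an integral multiple of $p^{-v'}$ times one of
\[
X^j\E_{12},\qquad p^{-1}bX^{-pt}\E_{21}\ \ (t\ge j),\qquad p^{-1}bX^{-pt}\E_{22}\ \ (pt\ge pj+q-j).
\]
These three matrices lie in $p^{(t-1)/6}\fJ$. If the term is not resonant then $j=2$ and $v'=0$, and they lie in $\fN$.
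\end{proof}

Now fix $j=m+qn>0$. Put $n'=n+j$ and $N=e-j=q\eps$, so that $z=n+\eps$ and $Z=n'+p\eps$. A bar denotes the substitution $(d,d^*)\mapsto(d+N,d^*-N)$, with $m$ and $j$ unchanged; it sends $\eps$ to $-\eps$. Let $\cI=\Z\cap[d-n,d+n']$, and define
\begin{gather*}
H_0=\prod_{|i|\le n}(\eps+i),\qquad H_\infty=\prod_{|i|\le n'}(p\eps+i),\qquad \Omega=-\frac{\pi^j}{H_0H_\infty},\\
A=\prod_{i\in\cI}(i+p\eps)(i-\eps),\qquad B=\prod_{i=d}^{d+j}i(i+N),\qquad r_1=\prod_{i=1}^n(d-i)(d^*+i),\\
r=\tfrac12(r_1+\bar r_1),\qquad\Gamma'=\Omega r^2B,\qquad\delta=\Omega A-\Gamma',\\
\mathsf a_0=\begin{pmatrix}0&AX^j/H_0\\-H_0BX^{-j}&0\end{pmatrix},\qquad
\mathsf a_\infty=\begin{pmatrix}0&-H_\infty X^{pj}\\ABX^{-pj}/H_\infty&0\end{pmatrix}.
\end{gather*}

\begin{lemma}\label{mirror}
Regard $d$ and $\eps$ as indeterminates. Then the formal series $Y_0^{-1}\mathsf a_0\bar Y_0$ and $Y_\infty^{-1}\mathsf a_\infty\bar Y_\infty$ are the same Laurent polynomial $K$, with degrees in $[-j,pj]$. Also $\det Y=\det J$.
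\end{lemma}

\begin{proof}
Coefficient by coefficient these are identities of rational functions. So we may take $d$ to be a positive integer and $\eps$ a much larger one. Both $W_d$ and $W_{d+j}$ are bases of the module of Laurent polynomial sections in \eqref{M}. Hence
\[
K=(d+1)_j\prod_{i\in\cI}(i-\eps)\cdot W_d^{-1}W_{d+j}\begin{pmatrix}0&1\\\bar b&0\end{pmatrix}
\]
is a Laurent polynomial. Passing from $d$ to $d+j$ lowers $z$ by $2n+1$, lowers $Z$ by $2n'+1$, and lowers both $z-d$ and $Z+d$ by $|\cI|$. The parameters $(d+j,d+N,q-m)$ of $W_{d+j}$ are symmetric to the barred ones. Substituting the two lines of \eqref{W} gives the two expressions for $K$, and these bound its degrees.
\end{proof}

When $j$ is a resonance of depth $v$, put $\|i\|=\min\{v_p(i),v\}$ and
\[
\Sigma=\sum_{i\in\cI}\|i\|,\qquad v_1=\max_{i\in\cI}\|i\|,\qquad\iota=\lg|\cI|,\qquad g=\Sigma+\tfrac12v_p(\Omega).
\]
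Put $\theta=(j+1)/6$ if $j\ge2$, and $\theta=0$ if $j=1$.

\begin{lemma}\label{val}
Let $j>0$ be a resonance of depth $v$.
\begin{enumerate}
\item $v_p(H_0)=v+2v_p(n!)$ and $v_p(H_\infty)=v+1+2v_p(n'!)$. Moreover $\iota\le v_1$ and $g+v-v_1\ge\frac{j-1}2-\iota\ge\theta+\iota$. In particular $g\ge-v$.
\item $\Omega A$ and $\Gamma'$ have valuation at least $2g$, with equality if $v_1<v$. Also $v_p(\Gamma'/b)\ge2g-v_1-\iota$.
\item $v_p(\delta)\ge2\theta$, and $v_p(\delta)\ge j$ if $n=0$.
\item $v_p(r)\ge2v_p(n!)$ and $v_p(rB/b)\ge\max\{\Sigma,2v_p(n'!)\}$, and likewise for $r_1$ and $\bar r_1$. With $(r_1-\bar r_1)/N$ in place of $r$, the two factorial bounds hold after subtracting $\lg n$ and $\lg n'$ respectively.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We have $n\le v$ and $|\cI|=n+n'+1\le12v+2<p^{v+1}$. This gives the valuations of $H_0$ and $H_\infty$, and $\iota\le v_1$. Counting the multiples of $p,\dots,p^\iota$ in $\cI$ gives $\Sigma-v_1\ge v_p(|\cI|!)-\iota\ge v_p(n!\,n'!)-\iota$, which is the first bound on $g$. For the second, $\iota=0$ if $n=0$, while $j\ge11$ and $2\iota\le j/5$ if $n\ge1$.

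(2) Both $A$ and $r^2B$ are averages, with denominators dividing $4$, of products
\begin{equation}\label{shape}
\prod_{i\in\cI}(i+*\eps)(i+*\eps),
\end{equation}
where each $*$ stands for an integer. Such a product has valuation at least $2\Sigma$, with equality if $v_1<v$. Any two of them are congruent modulo $p^{2\Sigma+v-v_1}$. Division by $b$ removes the factors $d$ and $d+j+N$, and $\|d\|+\|d+j\|\le v_1+v_p(j)\le v_1+\iota$.

(3) We have $(i+p\eps)(i-\eps)=i(i+N)-p\eps^2$ and $\prod_{i\in\cI}i(i+N)=r_1\bar r_1B$. Also $r^2-r_1\bar r_1=(r_1-\bar r_1)^2/4$. Hence $v_p(A-r^2B)\ge2(\Sigma+v-v_1)$, and one more power of $p$ is gained when $n=0$. Now use (1).

(4) The product $r_1$ consists of two runs of $n$ consecutive integers, and $\bar r_1B/b=\prod_{i=1}^{n'}(d+i)(d^*-i)$ of two runs of length $n'$. Interchanging $r_1$ and $\bar r_1$ changes the factors only modulo $N$. Count multiples of powers of $p$ as in (1). Omitting one factor lowers the resulting bound by at most $\lg n$ or $\lg n'$. Finally, modulo $N$ the factors of $\bar r_1B/b$ include every element of $\cI$.
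\end{proof}

For $j\equiv e\bmod q$ of either sign, let $c=d+j/2$. Put $\Gamma_j=(\gamma_c/\rho_d^2)^{\operatorname{sgn}j}$ if $c$ is a centre, and $\Gamma_j=0$ otherwise. In the first case $j$ and $c$ have the same depth.

\begin{lemma}\label{gamma}
\begin{enumerate}
\item Let $j$ be a resonance of depth $v$; if $j<0$, define the quantities above after applying the symmetry. Then $v_p(\Gamma_j-\Gamma')\ge2g+v-v_1$, and $\Gamma_j-\Gamma'=\delta$ if $|j|=1$.
\item If $c$ is on the path of $d$ and $j$ is not a resonance, then $v_p(\Gamma_j)\ge(|j|-1)/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\pm$ be the sign of $j$. Put $\eps=(e-j)/q$, $n=\lfloor|j|/q\rfloor$, and $n'=n+|j|$. Let $\cI$ be the set of $n+n'+1$ consecutive integers with midpoint $c$. For $j<0$, the symmetry translates this set by $q\eps$ and changes the sign of $\eps$, which affects neither the shape \eqref{shape} nor $A$.

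Suppose that $c$ is a centre, and let $j_0=c^+-c^-$. The definition of $\rho$ gives
\[
\frac{\rho_{c^+}}{\rho_{c^-}}=-p^{j_0-1}\frac{\prod_{i=c^-}^{c^+}(i+p\eps)(i-\eps)}{\eps^2\prod_{i=1}^{j_0}(i^2-p^2\eps^2)}.
\]
The number $\Gamma_j$ is this times the square of $\rho_{c^-}/\rho_d$ if $j>0$, or of $\rho_d/\rho_{c^+}$ if $j<0$. That square is
\[
p^{|j|-j_0}\,\frac{\prod'(i-\eps)^2\,\prod''(i+p\eps)^2}{\prod_{i=1}^n(i\pm\eps)^2\,\prod_{i=j_0+1}^{n'}(i\pm p\eps)^2}.
\]
Here $\prod'$ runs over the part of $\cI\setminus[c^-,c^+]$ on the same side of $c$ as $d$, and $\prod''$ over the other part. For a resonance, $\Gamma_j$ is thus $\Omega$ times a product \eqref{shape} times a unit congruent to $1$ modulo $p^{v-\iota}$. For $|j|=1$ it is exactly $\Omega A$. This proves (1) for centres.

If $c\le0$, then $0\in\cI$ and $|j|\ge2$. If $c\ge D$, then $\eps=z-n\ge d-n$, and $h<(p+1)c^+$ gives $\eps\le c^+$; so $\eps\in\cI$ and $A=0$. In both cases $v_1=v$, and (1) follows from lemma~\ref{val}(2).

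In (2), let $v$ be the depth of $c$. For $1\le i\le n$, the valuation of $\eps\pm i$ is the depth of a centre between $c$ and $d$. It is at most $v$, and hence at most $v_p(i)$. The formulas above give
\[
v_p(\Gamma_j)\ge|j|-1-2v-2n-4v_p(n!).
\]
Now use $v\le(|j|-2)/10$, $n\le|j|/10$, and $v_p(n!)\le n/10$.
\end{proof}

\section{Computing the Frobenius matrix}

If there is no resonance and $\alpha/\rho_d$ is a unit, then the matrix of lemma~\ref{frame} is normal by lemma~\ref{terms}(3). In general we remove the resonances one at a time, starting with the deepest.

Let $v$ be the depth of a resonance. Let $Y^{[v]}$ be the sum of $J$ and the terms of height less than $R_v$. By \eqref{sep}, those terms which do not belong to this resonance have depth less than $v$. The difference $\det Y^{[v]}-\det J$ is divisible by $b$ and has only monomials of height at least $R_v$. So lemma~\ref{terms}(1) gives
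\begin{equation}\label{det}
\det Y^{[v]}/\det J\in1+bp^{13v+1}\mathcal O,\qquad (Y^{[v]})^{\pm1}\in p^{-v}\fO.
\end{equation}
Put $P_v(\ell)=(Y_\infty^{[v]})^{-1}\Lambda(\ell)\varphi(Y_0^{[v]})$. Let $\mathbf P(v,\ell)$ be the assertion that some frame has its matrix in $P_v(\ell')+p^{5v+1}\fJ$, for some $\ell'$ with $v_p(\ell'/\ell-1)\ge5v+1$.

\begin{proposition}\label{fold}
Let $j$ be a resonance of depth $v$ and sign $\pm$. Either \textup{(I)} there are resonances of smaller depth, and $w$ is the largest of their depths, or \textup{(II)} there are none, and $w=0$. Suppose that $\mathbf P(v,\ell)$ holds and that
\[
\ell_1^{\pm1}=\ell^{\pm1}+\Gamma_j\ell^{\mp1},\qquad 2v_p(\ell^{\pm1})\le v_p(\Gamma_j),\qquad|v_p(\ell_1)|\le w.
\]
In case \textup{(I)}, $\mathbf P(w,\ell_1)$ holds. In case \textup{(II)}, some frame has a normal matrix with parameter congruent to $\ell_1$ modulo $p^{1/2}$, provided that $\ell_1^2-1$ is a unit if $|j|=1$.
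\end{proposition}

\begin{proof}
By symmetry assume that $j>0$. Put $\theta^+=\max\{\theta,\frac23\}$. In case (I), \eqref{sep} gives $j\ge90w+9$, so
\[
\theta\ge15w+\tfrac53,\qquad v\ge9w.
\]
In this proof $Y$ means $Y^{[v]}$, and $\dot f=(\bar f-f)/N$. The denominators in $\bar Y$ have the same valuations as those in $Y$. So the barred terms obey the same bounds, with $\fA$ in place of $\fJ$.

\emph{Step 1: the parameter.} We have $v_p(\ell)=\min\{v_p(\ell_1),\frac12v_p(\Gamma_j)\}\ge-v$. We also have $v_p(\ell)\le g$. Indeed, if $v_1<v$ then $v_p(\Gamma_j)=2g$, and if $v_1=v$ then $g\ge\theta\ge w$.

Replace $\ell$ by the number $\ell'$ in $\mathbf P(v,\ell)$, and $\ell_1$ by $\ell'+\Gamma'/\ell'$. By lemmas~\ref{val} and~\ref{gamma}, the change in $\ell_1$ has valuation at least $\min\{4v+1,\theta\}$, and at least $1$ if $j=1$. This is within the precision claimed. So we may assume that $\ell'=\ell$ and $\ell_1=\ell+\Gamma'/\ell$. Note that $\Gamma'/\ell^2$ and $\ell_1/\ell$ are integral.

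\emph{Step 2: removing the pole.} Put
\[
\mathsf u_0=1+\frac r{H_0}X^j\E_{12},\qquad\mathsf u_\infty=1+\frac{rB}{H_\infty}X^{-pj}\E_{21},\qquad Y^\circ=\mathsf u^{-1}Y.
\]
Then $\bar{\mathsf u}=\mathsf u^{-1}$. Let $Y^\flat$ be $Y$ with the terms belonging to $j$ deleted. A difference quotient of a denominator of depth $v'$ costs at most a further $v'$. So lemma~\ref{terms} gives $Y^\flat\in p^{-w}\fO$ and $\dot Y^\flat\in p^{-2w}\fA$. We claim that
\begin{equation}\label{reg}
Y^\circ\in Y^\flat+p^{\theta^+-2w}\fJ,\qquad\dot Y^\circ\in\dot Y^\flat+p^{\theta^+-3w}\fA.
\end{equation}

By \eqref{res} and its symmetric version, the terms belonging to $j$ add up, in heights less than $R_v$, to the value at the pole of the other row of $Y$, multiplied on the left by
\[
\mathsf R_0=\frac{r_1}{H_0}\prod_{i=1}^n\Big(1-\frac{\eps^2}{i^2}\Big)X^j\E_{12},\qquad
\mathsf R_\infty=\frac{\bar r_1B}{H_\infty}\prod_{i=1}^{n'}\Big(1-\frac{p^2\eps^2}{i^2}\Big)X^{-pj}\E_{21}.
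\]
Therefore $(1-\mathsf R)Y=Y^\flat+\eps\mathsf RY^\sharp$, up to monomials of height at least $R_v$. Here $Y^\sharp$ is the sum of the terms of the other row, each multiplied by a constant which is unchanged by the bar. In $Y_0$, the constant for a term with denominator $\zeta-i$ is $1/(n-i)$. On both circles its valuation is $-v'$ for a term of depth $v'$, except that it is $1$ for a term belonging to no integer.

The neglected monomials lie in $p^{(R_v-j-1)/6-v-w}\fJ$, so they lie in $p^{\theta^+}\fJ$ even after division by $N$. By the proof of lemma~\ref{terms}, $\eps\mathsf R\in p^\theta\fJ$, and its difference quotient is in $p^\theta\fA$. By the lemma itself, $Y^\sharp\in p^{-2w}\fJ$ and $\dot Y^\sharp\in p^{-3w}\fA$. If $j\le2$, both of these exponents improve to $\frac23$, because any term of the other row which belongs to an integer is non-resonant and has height at least $8$. So \eqref{reg} holds with $(1-\mathsf R)Y$ in place of $Y^\circ$.

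It remains to multiply by $1-\mathsf R'$, where $\mathsf R'=\mathsf u-1-\mathsf R$. The coefficient of $\mathsf R'_0$ is
\[
\frac{\bar r_1-r_1}{2H_0}+\frac{r_1}{H_0}\Big(1-\prod_{i=1}^n\Big(1-\frac{\eps^2}{i^2}\Big)\Big).
\]
The first summand is fixed by the bar and has valuation at least $-\lg n$, by lemma~\ref{val}(4). The second has valuation at least $v-2\lg n$. For $\mathsf R'_\infty$, after division by $b$, the corresponding bounds are $-1-\lg n'$ and $v+1-2\lg n'$. For $j\ge3$ these are the losses allowed for in \eqref{vth}. For $j\le2$ we have $\mathsf R'_0=0$, and the first summand of $\mathsf R'_\infty$ vanishes. Thus $\mathsf R'\in p^{\theta^+}\fJ$ and $\dot{\mathsf R}'\in p^{\theta^+}\fA$, which proves \eqref{reg}.

\emph{Step 3: a computation with monomial matrices.} Let square brackets denote the matrix whose upper right entry is multiplied, and whose lower left entry is divided, by $\eta=H_\infty X^{pj}$. Direct multiplication gives $\mathsf u^{-1}\mathsf a\,\mathsf u^{-1}=rB+\mathsf n$ and $P_v(\ell)=(Y_\infty^\circ)^{-1}M\varphi(Y_0^\circ)$, where
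\[
\mathsf n_\infty=\begin{bmatrix}0&-1\\B\delta/\Omega&0\end{bmatrix},\quad
\varphi(\mathsf n_0)=\begin{bmatrix}0&-\delta\\B/\Omega&0\end{bmatrix},\quad
M=\begin{bmatrix}1/\ell&-\Omega r/\ell\\-rB/\ell&\ell_1\end{bmatrix}.
\]
By lemma~\ref{val}(3), $\kappa=\delta/\ell_1^2$ has valuation at least $5w+1$. By Hensel's lemma there is $y=O(\kappa)$ such that $\psi=(1+y)/\ell_1$ satisfies $y=\delta\psi(\psi-y/\ell)$. Put
\[
s=\Omega r\psi/\ell,\qquad\mathsf g=1+s\mathsf n.
\]
Then $1-srB=\psi\ell-y$. Both matrices $\mathsf g$ have determinant $1+\Gamma'\delta\psi^2/\ell^2=1+O(\kappa)$, and
\[
(1-s\mathsf n_\infty)\,M\,\varphi(\mathsf g_0)=\begin{bmatrix}\psi-y/\ell+\Gamma'y\psi/\ell^2&0\\[2pt]\frac{rB}\ell\big(y-\delta\psi/\ell+\Gamma'\delta\psi^2/\ell^2\big)&*\end{bmatrix}.
\]
Using $v_p(rB/b)\ge\Sigma$ and $v_p(\ell)\le g$, the lower left corner lies in $p^{s'}\fJ$ with
\[
s'=v_p(\delta)+\tfrac j6-v_p(n'!)-\tfrac12+\tau-2w.
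\]
Since $v_p(n'!)\le j/6$, lemma~\ref{val}(3) gives $s'\ge\theta^+-2w$. As $\det M=1$, we conclude that
\begin{equation}\label{Mprime}
M':=\mathsf g_\infty^{-1}M\varphi(\mathsf g_0)\in\Lambda(\ell_2)+p^{\theta^+-2w}\fJ,\qquad\ell_2=\ell_1(1+O(\kappa)).
\end{equation}

Next put $Q=Ns\,\mathsf g^{-1}(rB+\mathsf n)$. Since $\mathsf n^2=-B\delta/\Omega$, we have
\begin{equation}\label{Q}
Q=(1+O(\kappa))\,N\Gamma'\psi/\ell+(1+O(\kappa))\,N\Omega r\psi^2\,\mathsf n.
\end{equation}
The scalar part, divided by $b$, has valuation at least $v+g-v_1-\iota-w\ge\theta-w$. On the outer circle, lemma~\ref{val}(4) gives
\[
v_p(N\Omega r\eta)\ge\tfrac j3\ge\theta+\tau,\qquad v_p\big(NrB/(b\eta)\big)\ge\tfrac{2j}3-1\ge\theta-\tau.
\]
Hence $Q\in p^{\theta-2w}\fL$. Dividing the second summand of \eqref{Q} by $N\psi\ell$ shows that $\mathsf g\in1+p^{-v}\fJ$. The matrix $\mathsf a$ arises from $\mathsf n$ on replacing $\delta$ by $\Omega A$, whose valuation is at least $-2v$. So $s\mathsf a\in p^{-3v}\fJ$.

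\emph{Step 4: the change of frame.} On each circle, the polynomial $K$ of lemma~\ref{mirror} agrees in heights less than $R_v-j$ with $K'=(\det J)^{-1}\operatorname{adj}(Y)\,\mathsf a\,\bar Y$. Every monomial has non-positive height on one of the circles. So $K$ is defined at our values of $d$ and $\eps$.

We have $sK'\in p^{-5v}\fL$. By lemma~\ref{terms}(1), its monomials of height at least $R_v-j$ lie in
\[
p^{(R_v-2j-2)/6-5v}\fL\subset p^{6v+5/6}\fL.
\]
The polynomial $sK$ has no monomials of such height on the outer circle. Those on the inner circle are monomials of $sK'_\infty$, and they gain at least $(R_v-j)/3$ in passing from the outer circle to the inner one. With \eqref{det}, we get $sK\in Y^{-1}s\mathsf a\bar Y+p^{6v+5/6}\fL$ on both circles.

Put $G=1+s(K-rB)$. Since $Y^{-1}\mathsf a\bar Y=(Y^\circ)^{-1}(rB+\mathsf n)(Y^\circ+N\dot Y^\circ)$, we obtain
\begin{equation}\label{G}
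G=(Y^\circ)^{-1}\mathsf g\,Y^\circ(1+\cE),\qquad\cE\in(Y^\circ)^{-1}Q\dot Y^\circ+p^{5v-2w+5/6}\fL.
\end{equation}
If $j\ge3$, this gives $\cE\in p^{\theta-5w}\fL$. If $j=2$, then $\dot Y^\circ\in p^{1/6}\fA$ by \eqref{reg} and the proof of lemma~\ref{terms}, so $\cE\in p^{2/3}\fL$. If $j=1$, then $\bar b-b=N$ and $Z=1+p\eps$, and the same references give
\begin{equation}\label{j1}
\dot Y_0^\circ\in p^{\theta_0}\fA,\qquad\dot Y_\infty^\circ\in X^{-1}\E_{21}+p^{\theta_0}\fA;
\end{equation}
in particular $\cE\in p^{1/3}\fL$.

In all cases $\det G/\det\mathsf g-1$ has positive valuation on both circles, hence on $\mathscr A$. So $G$ is invertible on $\mathscr A$. Divide its first column by $\det G/\det\mathsf g$. The new $1+\cE$ has determinant $1$, so $\cE_{11}=(\cE_{12}\cE_{21}-\cE_{22})/(1+\cE_{22})$. The bounds on $\cE$ therefore hold with $\fJ$ in place of $\fL$.

Change the frame by $G$. Since $G^{\pm1}\in p^{-v-2w}\fO$, the new matrix lies in
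\begin{equation}\label{new}
(1+\cE_\infty)^{-1}(Y_\infty^\circ)^{-1}M'\varphi(Y_0^\circ)\,\varphi(1+\cE_0)+p^{3v-4w+1}\fJ.
\end{equation}

\emph{Step 5: conclusion.} In case (I), \eqref{reg} and lemma~\ref{terms}(1) give $Y^\circ\in Y^{[w]}+p^{13w+4/3}\fJ$. The three middle factors of \eqref{new} lie in $p^{-w}\fO$. Replacing $Y^\circ$ by $Y^{[w]}$ thus causes an error in $p^{9w+4/3}\fJ$. Dropping the $\cE$ and replacing $M'$ by $\Lambda(\ell_2)$ causes an error in $p^{\theta-8w}\fJ$. So \eqref{new} lies in $P_w(\ell_2)+p^{5w+1}\fJ$, as required.

In case (II) no term of $Y^\flat$ is resonant. By lemma~\ref{terms}(3) and \eqref{reg}, modulo $\fN$ the matrix $\varphi(Y_0^\circ)$ is $\varphi(J_0)$, and $Y_\infty^\circ$ is $J_\infty$ plus the leading terms. If $j\ge2$, all remaining errors lie in $p^{2/3}\fJ\subset\fN$, and \eqref{new} is normal with parameter $\ell_2$.

If $j=1$, then \eqref{Q}, \eqref{G}, and \eqref{j1} give $\varphi(\cE_0)\in\fN$ and
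\[
\cE_\infty\in\frac{N\Gamma'}{\ell\ell_1}X^{-1}\E_{21}+\fN.
\]
This adds to the leading term $bX^{-1}\E_{21}/Z$, and $Z\equiv1\bmod p$. So we must show that $1+N\Gamma'/(b\ell\ell_1)$ is a unit. Here $\Gamma'=-b\bar b/(\eps^2(1-p^2\eps^2))$. The numbers $\sigma_1=b/(\eps\ell)$ and $\sigma_2=\bar b/(\eps\ell)$ are integral because $v_p(\ell)\le g=\Sigma-v$, and $\sigma_2-\sigma_1=q/\ell$. Modulo the maximal ideal we have $\ell_1/\ell\equiv1-\sigma_1\sigma_2$, and therefore
\[
1+\frac{N\Gamma'}{b\ell\ell_1}\equiv\frac{\ell_1+\sigma_2}{\ell_1},\qquad(\ell_1+\sigma_2)(\ell_1-\sigma_1)\equiv\ell_1^2-1.
\]
The last expression is a unit by hypothesis.
\end{proof}

\section{Proof of theorem~\ref{main1}}\label{sec5}

List the integers $j=2(c_i-d)$ along the path of $d$. By \eqref{sep}, the centres between $d$ and a resonant centre have smaller depth than it. So every resonance coming from a centre is on the list. Insert the other resonances, for which $\Gamma_j=0$, in such a way that the depths remain non-increasing. After division by $\rho_d$, the recursion \eqref{rec} becomes a sequence of steps
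\[
\ell\longmapsto\ell_1,\qquad\ell_1^{\pm1}=\ell^{\pm1}+\Gamma_j\ell^{\mp1},\qquad2v_p(\ell^{\pm1})\le v_p(\Gamma_j),
\]
leading from $\alpha/\rho_d$ to the unit $\ell_d(\alpha)$. In each step $v_p(\ell^{\pm1})=\min\{v_p(\ell_1^{\pm1}),\frac12v_p(\Gamma_j)\}$.

We claim that at every stage $|v_p(\ell)|$ is at most the depth of the next resonance on the list, and is $0$ if none remains. Argue backwards, and let $w$ be the bound for $\ell_1$. If $j$ is a resonance of depth $v$, then $w\le v$ and $v_p(\Gamma_j)\ge2g\ge-2v$, so $|v_p(\ell)|\le v$. If $j$ is not a resonance, apply lemma~\ref{gamma}(2). When a resonance remains, \eqref{sep} gives $|j|\ge R_w$, so $v_p(\ell_1/\ell-1)\ge5w+1$. When none remains, $v_p(\ell_1/\ell-1)\ge\frac12$. This proves the claim.

A resonance of depth $v$ satisfies $qp^v\le|e-j|<2h$, and $v_p(\rho_d)\le d+\log_pz$. Since $h\ge12$, the claim gives
\begin{equation}\label{half}
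v_p(\alpha)\le h/12+2\log_p(h/5)<h/2,
\end{equation}
so section~\ref{sec2} applies.

If there is no resonance, the matrix of lemma~\ref{frame} is normal. Otherwise let $v$ be the greatest depth of a resonance. Lemma~\ref{terms}(1) gives $Y\in Y^{[v]}+p^{14v+4/3}\fJ$, and with \eqref{det} this proves $\mathbf P(v,\alpha/\rho_d)$. As we have just seen, non-resonant steps preserve $\mathbf P$. Resonant steps are handled by proposition~\ref{fold}. Its last hypothesis holds because $|j|=1$ implies $e\equiv\pm1\bmod q$, and then genericity means $\lambda^2\ne1$.

We arrive at a normal matrix whose parameter is congruent to $\ell_d(\alpha)$ modulo $p^{1/2}$. Proposition~\ref{normal} now proves the theorem, and shows in addition that
\begin{equation}\label{lift}
\tilde\lambda\equiv\ell_d(\alpha)\bmod p^{1/2}.
\end{equation}

\begin{proof}[Proof of corollary~\ref{cor}]
Here $m=s+1-2d$, and $\binom{Z+d}d\equiv\binom{s+1-d}d\bmod p$ is a unit. So $v_p(a)=v_p(\rho_d)$, and it is enough to show that $v_p(\Gamma_j)>0$ along the path. By lemma~\ref{gamma}(2) we need only consider resonances. For these, lemmas~\ref{val} and~\ref{gamma} give
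\[
v_p(\Gamma_j)\ge|j|-1-2\iota-2(v-v_1)\ge|j|-1-2v.
\]
If $j=m+qn$ with $0\le n<d$, then $v=v_p(z-n)\le v_p\binom zd\le\frac{m-3}2$, and we are done. In all other cases the set $\cI$ in the proof of lemma~\ref{gamma} contains $0$, so $v_1=v$ and $v_p(\Gamma_j)\ge2\theta$. This is positive unless $j=-1$. In that case $d=1$ and $\Gamma_j=\rho_1$, which has positive valuation.
\end{proof}

\section{Proof of theorem~\ref{main2}}

Write $\Vb=\chi_1\oplus\chi_2$ with $\chi_2=\mu_{\lambda_0}\omega^{i_0}$. Since the ratio is ramified, we can choose the numbering so that $i_0\not\equiv0\bmod q$. Let $\mathcal D$ be the set of $d\in[1,D]$ such that $d\equiv i_0$ or $h-d\equiv i_0\bmod q$; all of these are indices. We compare a lower bound for the number of representations supplied by theorem~\ref{main1} with an upper bound for the total number. By the degree of $\sC_d$ we mean the degree of $\ell_d$.

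\begin{lemma}\label{count}
Among the $\sC_d$ with $d\in\mathcal D$ there is a pairwise disjoint family of total degree at least $|\mathcal D|$.
\end{lemma}

\begin{proof}
We prove this for each interval that occurs in the cutting procedure, using only the steps of \eqref{rec} that take place inside that interval. Any two elements of $\mathcal D$ have a centre between them. So an interval without centres in its interior contains at most one element of $\mathcal D$, and the statement is clear.

Now let the interval be cut at $c$, and take disjoint families for its two pieces. Each member lies on a circle. Its preimage under the step at $c$ is of one of two kinds. Either the inequality in \eqref{rec} is strict and the degree is unchanged, or it is an equality and the degree doubles. Keep all preimages of the first kind. Of the second kind, keep those from the piece which contributes the larger total degree. The total degree has not decreased. Preimages from the same piece are disjoint, and those kept from different pieces lie on different circles.
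\end{proof}

Let $\bar\rho$ be the non-split extension of $\chi_2$ by $\chi_1$, which is unique by genericity. Let $R$ be its deformation ring for crystalline lifts with Hodge--Tate weights $(0,h)$ and determinant $\chi^h$, over a sufficiently large ring of integers $\mathcal O_E$. Every $V_{k,a'}$ with reduction $\chi_1\oplus\chi_2$ has a lattice reducing to $\bar\rho$, and so gives a point of $R[1/p]$. The ring $R$ is flat and equidimensional of dimension two, and the trace of the crystalline Frobenius is an element of $R[1/p]$ \cite{Kis08}.

Choose a geometric Frobenius $\phi\in G_\infty$ with $\chi_1(\phi)\ne\chi_2(\phi)$. Let $t\in R$ be the eigenvalue of $\phi$ which lifts $\chi_2(\phi)$.

\begin{lemma}\label{upper}
Each value of $t$ is taken at no more than $|\mathcal D|$ points of $\operatorname{Spec}R(\overline\Q_p)$.
\end{lemma}

\begin{proof}
By the Breuil--M\'ezard theorem in the form \cite[Theorem~1.1]{Pas}, the cycle of the special fibre of $R$ is $\sum_\sigma z(\sigma)$. The sum runs over the Jordan--H\"older factors $\sigma=\det^i\otimes\Sym^l$ of $\Sym^{h-1}\overline{\mathbb F}_p^2$, with multiplicity, and the cycles $z(\sigma)$ do not depend on the weight.

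In particular, $z(\sigma)$ is the special fibre of the crystalline deformation ring with weights $(i,i+l+1)$. Since $l\le p-1$ and $\bar\rho$ is reducible, these lifts are twists of ordinary ones \cite{BLZ}. So $z(\sigma)=0$ unless $i\equiv i_0\bmod q$. If $i\equiv i_0$, such a deformation is uniquely determined by an arbitrary unramified deformation of its quotient character, because $H^0$ and $H^2$ of $\chi_1/\chi_2$ vanish. So $z(\sigma)$ is then a smooth formal curve with coordinate $t$.

For $l\ge p$, the representation $\Sym^l$ contains $\det\otimes\Sym^{l-p-1}$. The quotient is a principal series, whose two factors have $i\equiv0$ and $i\equiv l$. Hence the factors of $\Sym^{h-1}$ have exponents $0,\dots,D-1$, then $h-1,\dots,h-D$, and possibly $D$. At most $|\mathcal D|$ of these are congruent to $i_0$.

It follows that $R$ is finite and torsion-free of rank at most $|\mathcal D|$ over $\mathcal O_E[[t-[\chi_2(\phi)]]]$. After inverting $p$ the latter ring is a principal ideal domain, so $R[1/p]$ is free over it. The lemma follows.
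\end{proof}

For $d\in\mathcal D$, let $\mathscr U_d\subset\sC_d$ be the set on which $\Red(d,\lambda_d(\alpha))\cong\chi_1\oplus\chi_2$. It is the preimage under $\ell_d$ of one residue disk. By theorem~\ref{main1}, $t$ defines a function on $\mathscr U_d$.

This function is analytic. Indeed, all the parameters $\ell$ in section~\ref{sec5} have constant valuation on $\sC_d$, and the limits in propositions~\ref{normal} and~\ref{fold} converge uniformly. So the construction can be carried out over the affinoid part of $\sC_d$ where $\Red(d,\lambda_d(\alpha))$ is generic. It yields an \'etale $\varphi$-module over the ring of power-bounded functions. Completing along a residue class, we get a representation of $G_\infty$ over a complete local ring, and $t$ is an element of that ring.

Let $t_0$ be the value of $t$ at the given representation $V_{k,a}$. By \eqref{lift}, on $\mathscr U_d$ we have $t\equiv\chi(\phi)^{i_0}\ell_d^{\pm1}\bmod p^{1/2}$, where the sign is $-$ if $d\equiv i_0$. By Rouch\'e's theorem, over the disk $v_p(t-t_0)\ge\frac14$ the map $t$ on $\mathscr U_d$ is finite, of the same degree as $\sC_d$. By \eqref{half}, distinct $\alpha$ give distinct values of $\alpha+p^h/\alpha$. So lemma~\ref{count} shows that, for all but finitely many values in this disk, the sets $\mathscr U_d$ supply at least $|\mathcal D|$ points of the corresponding fibre of $t$. By lemma~\ref{upper} they supply the whole fibre.

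The generic fibre of $R$ has no isolated points, and $t$ has finite fibres. So the point given by $V_{k,a}$ is a $p$-adic limit of points supplied by the $\mathscr U_d$. The trace of Frobenius is continuous, and the finitely many sets $\mathscr U_d$ are closed in the $p$-adic topology. Hence $T^2-aT+p^h$ has a root in some $\mathscr U_d$. This proves theorem~\ref{main2}.\qed

\end{document}
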